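\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Question}{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mc}{\overline{M}}

\title{Non-Uniruledness of Moduli of Pointed Curves \\ via Supersingular Tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Mathematics Subject Classification}: 14H10, 14G17, 14M20}

\begin{document}

\begin{abstract}
We prove that, for every genus $g\ge 2$ and every prime $p\ge 29$, the moduli
space of $n$-pointed genus $g$ curves in characteristic $p$ is not uniruled,
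even inseparably, once $n$ is large. The analogous statement in genus one is
due to Sawin. The obstruction is a class in the top $p$-adic \'etale cohomology
group, which we obtain by degenerating to a rational curve with $g$
supersingular elliptic tails.
\end{abstract}

\maketitle

\section{Introduction}

Whether the general curve of a given genus moves in a rational family is one of
the oldest questions about moduli. Over the complex numbers, negative answers
come from pluricanonical forms: $\Mc_g$ is of general type for $g\ge 24$
(\cite{HM}, \cite{EH}), and so is $\Mc_{g,n}$ for $g\ge4$ and $n$ large
(\cite{Lo}). In characteristic $p$ this reasoning breaks down, because a
variety of general type can be unirational (\cite{Sh}).

This paper concerns the moduli space $\Mc_{g,n}$ of stable $n$-pointed genus $g$
curves in characteristic $p$. A variety $M$ of dimension $d$ is called
\emph{uniruled} if there is a dominant rational map
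$\mathbb{P}^1\times B\dashrightarrow M$ with $\dim B=d-1$. We do not require the
map to be separable.

Obstructions which survive inseparable maps were found by Ekedahl \cite{Ek} and
Esnault \cite{Es} in the action of Frobenius on cohomology; see \cite{PZ} for a
version in Witt vector cohomology. With such an obstruction, Will Sawin
\cite{Sa} proved that $\Mc_{1,n}$ is not uniruled for $n\ge p\ge 11$. His proof
rests on Deligne's description of the cohomology of $\Mc_{1,n}$ by cusp forms and
on congruences between these forms. No such description is available for
arbitrary genus, and we know of no published result of this kind for $g\ge2$.

We show that \emph{for every $g\ge2$ and every prime $p\ge29$, the space
$\Mc_{g,n}$ is not uniruled in characteristic $p$ for all sufficiently large $n$}
(Theorem~\ref{main}). The bound on $p$ does not depend on the genus. The proof
gives no explicit bound on $n$, and it does not answer Sawin's question on the
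unpointed spaces $\Mc_g$.

In Section~\ref{obstruction} we reduce the theorem to the existence of a
valuation on the Igusa cover of $\mathcal{M}_g$ for which the values of modular
forms lie in no half-space. In Section~\ref{hassewitt} we study the Hasse--Witt
matrix along the boundary of $\Mc_g$ and prove a nefness statement by splitting
families of stable curves into components of lower genus. The valuation is
constructed in Section~\ref{valuation}, and in Section~\ref{conclusion} we check
that it has the required property.

\section{Canonical Forms and an Obstruction to Uniruledness}\label{obstruction}

We fix $g\ge2$ and a prime $p\ge29$, and we put $N=3g-3$,
$k=\overline{\mathbb{F}}_p$ and $W=W(k)$. The moduli stack is denoted by
$\Mb_{g,n}$ and its coarse space by $\Mc_{g,n}$. Both are taken over $k$ unless a
subscript $W$ appears. Let $\E$ be the Hodge bundle and $\lambda=\det\E$. A power
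of $\lambda$ is the pullback of an ample line bundle under the Torelli map from
$\Mb_{g,W}$ to the minimal compactification $A^*_{g,W}$ (\cite{FC}, Chapter~V).
In particular, $\lambda$ is big on both fibers of $\Mb_{g,W}$.

We call a rational form of top degree \emph{nilpotent} if it is killed by a power
of the Cartier operator $\mathcal{C}$. The following criterion is a variant of
those in \cite{Sa} and \cite{PZ}. The lift to $W$ serves to exclude torsion.

\begin{Proposition}\label{forms}
Let $n\ge1$ and $d=N+n$. Assume that $\Mb_{g,n,W}$ has a regular relative
$d$-form whose reduction modulo $p$ is not nilpotent. Then
$H^d_{\text{\rm \'et}}(\Mc_{g,n},\Q_p)\ne0$, and $\Mc_{g,m}$ is not uniruled for
any $m\ge n$.
\end{Proposition}

\begin{proof}
The coarse space $X$ of $\Mb_{g,n,W}$ is normal, flat and projective over $W$.
Its special fiber $X_0$ is integral and universally homeomorphic to
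$M=\Mc_{g,n}$. The given form is regular at the generic point of $X_0$, where
there are no automorphisms, and at the codimension one points of characteristic
zero. It is therefore a section of the dualizing sheaf of $X/W$, and it defines
a linear map $\ell:H^d(X,\cO)\to W$.

The Cartier operator is dual to Frobenius. Hence the reduction of $\ell$ is
nonzero on the image of every power of Frobenius in $H^d(X_0,\cO)$. The
intersection of these images is spanned by Frobenius-fixed vectors, so by the
Artin--Schreier sequence $\ell$ is nonzero on some class in
$H^d(X_0,\Z/p)$. A projective variety of dimension $d$ over $k$ has no cohomology
with $\Z/p^r$-coefficients above degree $d$, so this class lifts to
$H^d(X_0,\Z_p)$. The maps of \'etale sheaves $\Z/p^r\to\cO_X/p^r$ give
$\Z_p$-linear maps
$$
H^d(X_0,\Z_p)\longrightarrow H^d(X,\cO)\stackrel{\ell}{\longrightarrow}W,
$$
which send the lift to a unit. Thus $H^d(M,\Q_p)\neq0$.

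Suppose that $M$ is uniruled. By properness of the stack of stable maps
(\cite{AO}), there are a projective variety $B$ of dimension $d-1$, a family
$Y\to B$ of nodal curves of genus zero, and a surjective morphism $Y\to M$.
Proper base change gives $H^d(Y,\Q_p)=H^d(B,\Q_p)=0$. By \cite{KV}, Theorem~2.1,
there is a finite surjection $Z\to M$ with $Z$ smooth, connected and projective.
By \cite{dJ}, a component of $Y\times_MZ$ which dominates $Z$ has a smooth
projective alteration $Z'$. Consider
$$
H^d(M,\Q_p)\longrightarrow H^d(Z,\Q_p)\longrightarrow H^d(Z',\Q_p).
$$
The first map is injective by the trace, since $M$ is normal. The second is
injective because these groups embed functorially in rational crystalline
cohomology (\cite{Il}, II.5), where Poincar\'e duality applies. The composite
factors through $H^d(Y,\Q_p)=0$, a contradiction.

Finally, for $m\ge1$ the general fiber of $\Mc_{g,m+1}\to\Mc_{g,m}$ is a smooth
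curve of genus $g$. So if the source is uniruled, then so is the target.
\end{proof}

As in the theory of $p$-adic modular forms (\cite{Se}, \cite{Hi}), we now regard
modular forms as functions on the \emph{Igusa cover}. This is the finite \'etale
cover of the ordinary locus of $\mathcal{M}_g$ which classifies bases
$y_1,\dots,y_g$ of $H^1(C,\cO_C)$ consisting of Frobenius-fixed vectors. It is
generically a scheme. Let $K$ be the function field of one of its components.

For a multi-index $\mathbf{i}=(i_1,\dots,i_n)$ put
$y_{\mathbf i}=y_{i_1}\otimes\dots\otimes y_{i_n}$. Let $R\subset K$ be the
$k$-span of the functions
$$
\langle\Phi,y_{\mathbf i}\rangle,\qquad
\Phi\in H^0(\Mb_{g,W},\E^{\otimes n}),\quad n\ge0 .
$$
It is a subring of $K$. A section of $\lambda^w\subset\E^{\otimes gw}$ will be
identified with its value on $(y_1\wedge\dots\wedge y_g)^w$. With this
convention the Hasse invariant $H\in H^0(\Mb_g,\lambda^{p-1})$, which is the
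determinant of Frobenius on $H^1(C,\cO_C)$, becomes the function $1$.

\begin{Lemma}\label{lift}
The field of fractions of $R$ is $K$. Every element of $H^0(\Mb_g,\lambda^w)$
with $w>0$ has a power in $R$.
\end{Lemma}

\begin{proof}
The field $K$ is generated by the functions $\langle\phi,y_{\mathbf i}\rangle$,
where $\phi$ is a rational section of some $\E^{\otimes n}$ on $\Mb_g$. The
generic automorphism group has order at most $2$, so $\phi$ lifts to a rational
section over $W$ whose polar divisor $D$ is horizontal. By bigness, some
$\lambda^w(-D)$ has a nonzero section on the generic fiber. After scaling by a
power of $p$, this section is regular and nonzero along the special fiber. It
clears the denominators of the lift, and the first assertion follows.

Let $\Mb_{g,W}\to Z$ be the Stein factorization of the Torelli map. Its fibers
are geometrically connected, so the Stein factorization of $\Mb_g\to Z_k$ maps to
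$Z_k$ by a finite universal homeomorphism. Hence a power of any section of
$\lambda^w$ descends to $Z_k$. A further power lifts to $Z$ by Serre vanishing.
\end{proof}

Recall Abhyankar's inequality: the value group of a valuation of $K/k$ has
rational rank at most $N$, and it is isomorphic to $\Z^N$ if equality holds.

\begin{Proposition}\label{criterion}
Let $\nu$ be a valuation of $K/k$ with value group $\Lambda\cong\Z^N$. Assume
that the convex cone generated by $\nu(R\setminus0)$ is dense in
$\Lambda\otimes\R$. Then the hypothesis of Proposition~\ref{forms} holds for some
$n\ge1$.
\end{Proposition}

\begin{proof}
A dense convex cone is the whole space. So for each $a$ in the semigroup
$\nu(R\setminus0)$, some positive multiple of $-a$ lies in this semigroup, and
then so does $-a$. By Lemma~\ref{lift}, it follows that
$\nu(R\setminus0)=\Lambda$.

Choose $z_1,\dots,z_N\in K$ whose values are a basis of $\Lambda$. The monomials
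$z^a$ with $0\le a_i<p$ have distinct values modulo $p\Lambda$, so they are a
basis of $K$ over $K^p$. Put $\Theta=d\log z_1\wedge\dots\wedge d\log z_N$. If
$f=\sum f_a^pz^a$, then $\mathcal{C}(f\Theta)=f_0\Theta$. Moreover, $\nu(f)=0$
implies $\nu(f_0)=0$. Thus $f\Theta$ is not nilpotent when $\nu(f)=0$.

Let $\omega$ be the canonical bundle of $\Mb_{g,W}$ over $W$. As in the last
proof, some $\omega\otimes\lambda^w$ with $w>0$ has a section which is nonzero
modulo $p$. On the Igusa cover it becomes a form $h\Theta$. Choose $f\in R$ with
$\nu(f)=-\nu(h)$. Then $fh\Theta$ is not nilpotent. Nilpotent forms are a vector
space, so there is $\Phi\in H^0(\Mb_{g,W},\omega\otimes\E^{\otimes n})$, with
$n\ge1$, such that some $\Phi_{\mathbf i}=\langle\Phi,y_{\mathbf i}\rangle$ is not
nilpotent.

Each forgetful map is a universal curve, so the direct image of the canonical
bundle of $\Mb_{g,n,W}$ is $\omega\otimes\E^{\otimes n}$. Thus $\Phi$ is a
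regular top form on $\Mb_{g,n,W}$. Its pullback to the $n$-th power of the
generic curve over $K$ is $\sum\Phi_{\mathbf i}\otimes y_{\mathbf i}^*$. Since
$\mathcal{C}$ is dual to Frobenius, which fixes the $y_{\mathbf i}$, it sends this
form to $\sum\mathcal{C}(\Phi_{\mathbf i})\otimes y_{\mathbf i}^*$. Hence the
reduction of $\Phi$ is not nilpotent.
\end{proof}

\section{The Hasse--Witt Matrix of Stable Curves}\label{hassewitt}

Cutting a stable curve $C$ at all its separating nodes produces pieces which we
call \emph{blocks}. They are the vertices of a tree, and $H^1(C,\cO_C)$ is the
direct sum of their contributions. Let $U$ be a small affine \'etale neighborhood
of $C$ in $\Mb_g$. For a separating node $e$, let $u_e=0$ be the divisor of $U$ on
which $e$ persists. For blocks $\alpha,\beta$, let $u_{\alpha\beta}$ be the
product of the $u_e$ along the path from $\alpha$ to $\beta$.

On $u_e=0$ the bundle $\E^\vee$ splits into two Frobenius-stable summands, one
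for each side of $e$. A frame of $\E^\vee$ on $U$ is \emph{adapted} if each of its
vectors is assigned to a block and lies, on each divisor $u_e=0$, in the summand
of the side containing that block.

Adapted frames exist. Indeed, for a set $\Sigma$ of separating nodes let
$U_\Sigma$ be the locus where they all persist. We lift a basis vector of a block
$\alpha$ to each $U_\Sigma$ by descending induction on $\Sigma$, staying in the
summand of the piece which contains $\alpha$. At each step the previous lifts glue
to a section of this summand on a normal crossings divisor of the affine scheme
$U_\Sigma$, and this section extends.

In an adapted frame, the $(a,b)$ entry of the matrix of Frobenius is divisible by
$u_{\alpha\beta}$, where $\alpha,\beta$ are the blocks of $a,b$. The same holds for
the transition matrix $A$ between two adapted frames and for its inverse. Note
that the matrix of Frobenius changes by
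\begin{equation}\label{change}
T\longmapsto A^{-1}TA^{(p)},
\end{equation}
where $(p)$ raises all entries to the $p$-th power.

Fix a supersingular elliptic curve $E_0$ with automorphism group $\{\pm1\}$,
which exists as $p\ge13$, and fix a generator of $H^1(E_0,\cO)$. A \emph{comb} is a
smooth rational curve with $g$ tails isomorphic to $E_0$. For $g=2$ it is the union
of two copies of $E_0$. The group $H^1(\cO)$ of a comb has a standard basis
$e_1,\dots,e_g$. The next lemma is a counterpart of Fay's degeneration formula
for period matrices \cite{Fa}.

\begin{Lemma}\label{comb}
Let $\K\supset k$ be algebraically closed, and let $q_1,\dots,q_g\in\K^2$ be
pairwise independent. Let $T$ be a matrix over $\K$ with arbitrary diagonal
entries and with
$$
T_{ij}=\det(q_i,q_j)^{-2}\qquad(i\ne j).
$$
Then there is a smoothing of a comb over $\K[[t]]$ whose matrix of Frobenius, in
any frame lifting the standard basis, is $t^2T+O(t^3)$. Each node parameter has
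order $1$ if $g\ge3$, and order $2$ if $g=2$.
\end{Lemma}

\begin{proof}
Use an adapted frame, and let $s_i$ be the diagonal entries of Frobenius. The
Hasse invariant of elliptic curves has simple zeros. So the $s_i$ and the node
parameters are part of a system of local coordinates.

Let $g=2$, with node parameter $u$. By symmetry, the two off-diagonal entries have
the same linear term $cu$. At a superspecial point, the first-order variation of
the Hasse--Witt matrix is the Kodaira--Spencer map composed with an isomorphism
(see \cite{Ko}). The Torelli map from genus two curves of compact type to
$\mathcal{A}_2$ is \'etale. Hence $c\ne0$, and the lemma follows in this case.

Let $g\ge3$, and let $u_i$ be the parameter of the node of the $i$-th tail.
Attaching $E_0$ at each marked point maps $\Mc_{0,g}$ to $\Mb_g$. Take adapted
frames which restrict to the standard basis along $\Mc_{0,g}$. For $i\ne j$, the
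coefficient of $u_iu_j$ in the $(i,j)$ entry does not depend on the frame, by
\eqref{change}. It defines a section of the product of the $i$-th and $j$-th
cotangent line bundles on $\Mc_{0,g}$, which vanishes on every boundary divisor
separating $i$ from $j$. The sum of these divisors is exactly the divisor of
$dx_i\,dx_j/(x_i-x_j)^2$. So the leading term of the entry is
$$
c\,u_iu_j/(x_i-x_j)^2
$$
for a constant $c$, which is independent of $i,j$ by symmetry. If we smooth only
the nodes $i$ and $j$, we obtain a genus two component whose stable model has node
parameter $u_iu_j$, up to a unit. Thus $c\ne0$ by the previous case.

After acting by $SL_2(\K)$ we can write $q_i=(\sqrt c\,a_i)^{-1/2}(1,x_i)$. Now
take $u_i=ta_i$ and $s_i=t^2T_{ii}$.
\end{proof}

Call a block \emph{special} if it is isomorphic to $E_0$. A special block $i$
carries one vector of an adapted frame. Let $s_i$ be the corresponding diagonal
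entry of Frobenius. Let $\cJ\subset\cO_U$ be the ideal generated by the monomials
\begin{equation}\label{generator}
\prod_{i\in I}s_i\ \prod_{e\in\Sigma}u_e^2 .
\end{equation}
Here $I$ is a set of special blocks and $\Sigma$ is a set of separating nodes,
subject to one condition: every special block outside $I$ is joined to another
block of positive genus by a path in $\Sigma$.

\begin{Lemma}\label{ideal}
These ideals glue to an ideal sheaf $\cJ$ on $\Mb_g$, and $H$ is a section of
$\cJ\otimes\lambda^{p-1}$.
\end{Lemma}

\begin{proof}
A closed walk in a tree crosses each of its edges at least twice. Hence, by
\eqref{change}, a change of adapted frame has the effect
\begin{equation}\label{schange}
s_i\longmapsto A_{ii}^{p-1}s_i+\sum_\beta c_\beta\,u_{i\beta}^2,
\end{equation}
where $\beta$ runs over the other blocks of positive genus and the $c_\beta$ are
regular. This preserves $\cJ$.

The blocks of a nearby curve are obtained by merging blocks of $C$, and an adapted
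frame remains adapted. After shrinking $U$, a nearby special block arises only
from a special block $i$ of $C$, and it does so exactly where $s_i$ and all the
$u_{i\beta}$ above vanish. Where one of these functions is a unit, the condition
imposed on $i$ can be met by multiplying by a unit. So the definition is compatible
with localization.

Finally, expand $H$ as a sum over permutations. A special block is either fixed,
and then contributes $s_i$, or lies on a longer cycle. The product of the entries
along a cycle is divisible by $u_e^2$ for every $e$ in the subtree spanned by its
blocks. So each term belongs to $\cJ$.
\end{proof}

Let $\mathcal{Y}\to\Mb_g$ be the blow-up of $\cJ$, and put
$\cO(1)=\cJ\cO_{\mathcal Y}$. Let $\Delta_{irr}$ be the divisor of curves with a
non-separating node. As in \cite{CH}, we estimate degrees on a family of stable
curves one component at a time.

\begin{Proposition}\label{nef}
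The line bundle $L=\lambda^{24}(-\Delta_{irr})\otimes\cO(1)$ is nef on
$\mathcal{Y}$.
\end{Proposition}

\begin{proof}
Let $B\to\mathcal{Y}$ be a map from a smooth projective curve. After a finite base
change, the family over $B$ is glued along marked sections from families
$D\to B$ of stable pointed curves with smooth generic fiber. We call the nodes
which come from the gluing \emph{persistent} and the others \emph{isolated}.
Isolated nodes are counted with multiplicity. Divisor classes stand for their
degrees on $B$.

Among the generators \eqref{generator} at the generic point of $B$ which are
nonzero in $\cO(1)|_B$, choose one with $|I|$ minimal. Generators with smaller
$I$ vanish in $\cO(1)|_B$, so the sum in \eqref{schange} has no effect on it. It
therefore defines a nonzero rational map to $\cO(1)|_B$ from a line bundle of
degree $2\sum_{e\in\Sigma}(\psi_e+\psi'_e)$, where $\psi_e,\psi'_e$ are the
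cotangent classes of the two branches. The factors $s_i$ contribute degree zero,
because their blocks have constant modulus.

We bound the poles of this map. An isolated separating node cuts in two the
specialization of some block of the generic fiber. Call it \emph{essential} if each
half has positive genus or carries a node of $\Sigma$. At a point $b\in B$,
multiply our generator by $u_e^2$ for each essential node. Multiply it also by
$s_i$ for each special block which comes from a generic block of genus one not
isomorphic to $E_0$. None of these factors vanishes identically on $B$.

The product lies in $\cJ$. Indeed, a special block which comes from a generic block
of genus at least two is joined by essential nodes to another block of positive
genus. A path in $\Sigma$ between generic blocks of positive genus specializes to a
path of nodes of $\Sigma$ and essential nodes. All remaining special blocks have
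their factor $s_i$. On a smooth generic block $\alpha$ of genus one, the added
factors $s_i$ have total order at most $\deg j_\alpha=12\lambda_\alpha$. Therefore
\begin{equation}\label{degree}
\deg\cO(1)|_B\ \ge\ 2\sum_{e\in\Sigma}(\psi_e+\psi_e')
-2\,\#\{\text{essential nodes}\}-12\sum_{g(D)=1}\lambda_D .
\end{equation}

Give a marking $f$ of a family $D$ the weight $a_f=2$ if it belongs to a node of
$\Sigma$, the weight $1$ if it belongs to a non-separating node, and the weight $0$
otherwise. Give an isolated node the weight $2$ if it is essential, $1$ if it is
non-separating in the whole curve, and $0$ otherwise. Let $c_D$ be the total weight
of the isolated nodes of $D$. The degree of $\Delta_{irr}$ is the number of isolated
non-separating nodes minus $\sum_{a_f=1}\psi_f$. Since $\lambda=\sum\lambda_D$, by
\eqref{degree} it suffices to show that
\begin{equation}\label{component}
c_D\ \le\ \sum_fa_f\psi_f+
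\begin{cases}
0& g(D)=0,\\ 12\lambda_D& g(D)=1,\\ 24\lambda_D& g(D)\ge2.
\end{cases}
\end{equation}

Put two markings of weight one in the same \emph{group} if they are glued to each
other or connected outside $D$. Each such group has at least two members. Let each
marking of weight two, listed twice, form a group too. Consider an isolated node
which disconnects a fiber of $D$. It has weight one exactly when it splits a group.
If it has weight two, then each side of genus zero contains a whole group.

Suppose that $g(D)\ge1$. The relative dualizing sheaf of a family of stable curves
is nef in every characteristic (\cite{Ke}). Comparison with $\Mb_{g(D),1}$ then shows
that $\psi_f$ is at least the number of nodes cutting off a rational tail which
contains $f$. The weight of such a node is at most the sum of the $a_f$ on its tail.
So $\sum a_f\psi_f$ accounts for all these nodes. If $g(D)=1$, the other nodes have
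weight one and their number is $12\lambda_D$. If $g(D)\ge2$, their number is the
degree $\delta=12\lambda_D-\kappa_1\le12\lambda_D$ of the boundary on the unpointed
stable model. This gives \eqref{component} in both cases.

Suppose that $g(D)=0$. List the markings cyclically, each $f$ occurring $a_f$ times:
first one member of each group, then a second member of each group in the same
order, then the rest. A node of weight one separates at least two consecutive pairs
of the list, and a node of weight two separates at least four. For each consecutive
pair $f,f'$, the number of nodes separating them is at most $\psi_f+\psi_{f'}$.
Summing over the pairs gives $2c_D\le2\sum a_f\psi_f$, as required.
\end{proof}

\section{A Valuation on the Igusa Cover}\label{valuation}

We now choose the matrix in Lemma~\ref{comb}. Let $\K$ be the field of Hahn series
over $k$ with real exponents. It is algebraically closed and henselian, with
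valuation $v:\K^*\to\R$ and residue field $k$. The value of a vector is the minimum
of the values of its coordinates. In this section the letters $j,j'$ denote indices
strictly between $1$ and $g$, unless stated otherwise.

Choose $\zeta\in k$ with $\zeta^{p+1}=-1$ and $\zeta^4\ne1$. Let $Q$ be the matrix
which sends $e_1$ to $e_1+\zeta e_g$ and fixes the other basis vectors. We shall take
$T=QSQ^\top$ with $S$ symmetric. First choose the following $N$ entries of $S$, with
values close to those indicated:
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c|c}
S_{11}&S_{1j}&S_{1g}&S_{jj}&S_{jg}&S_{gg}\\ \hline
0&51+j\varepsilon&55&65+7j\varepsilon&69+2j\varepsilon&72
\end{array}
\end{equation}
Here $\varepsilon>0$ is small. The true values are perturbed from these by amounts
much smaller than $\varepsilon$, so as to be linearly independent over $\Q$. We use
only finitely many strict inequalities between the numbers in \eqref{table}, and
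they survive the perturbation. The sign $\approx$ means equality up to
$O(\varepsilon)$.

These choices determine the diagonal of $T$ and the entries
$$
T_{1j}=S_{1j},\qquad T_{1g}=\zeta S_{11}+S_{1g},\qquad T_{jg}=\zeta S_{1j}+S_{jg}.
$$
Let $\xi_j$ be square roots of $T_{jg}/T_{1j}=\zeta+S_{jg}/S_{1j}$, all with the same
residue. The values of the $S_{jg}/S_{1j}$ are distinct, so
$v(\xi_j-\xi_{j'})\approx18$ for $j\ne j'$. Put
$$
q_1=(T_{1g}^{-1/2},0),\qquad q_j=T_{jg}^{-1/2}\,(1,T_{1g}^{1/2}\xi_j),\qquad q_g=(0,1).
$$
The formula of Lemma~\ref{comb} recovers the entries above, and we use it to define
the remaining ones:
$$
S_{jj'}=T_{jj'}=\frac{T_{jg}T_{j'g}}{T_{1g}(\xi_j-\xi_{j'})^2},
\qquad v(S_{jj'})\approx66\qquad(j\neq j').
$$

Let $F(y)=Ty^{(p)}$ on $\K^g$. For $2\le l\le g$ put $m_l=\prod_{1<j<l}S_{jj}$, and
set
$$
\mu_1=S_{1g},\qquad \mu_l=m_lS_{1l}S_{lg}\quad(1<l<g),\qquad \mu_g=S_{11}m_gS_{gg}.
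$$

\begin{Lemma}\label{fixed}
The matrix $T$ is invertible. For $1\le l\le g$ there is a vector
$\eta_l\in\bigwedge^l\K^g$, fixed by $\bigwedge^lF$, with
$$
(p-1)\,v(\eta_l)=-v(\mu_l).
$$
Moreover, $\eta_1=a\,(1,z_2,\dots,z_{g-1},\zeta+z_g)$ with $a\in\K^*$,
$v(z_j)\approx14$ and $v(z_g)\approx17$.
\end{Lemma}

\begin{proof}
We have $2v(S_{ab})>v(S_{aa})+v(S_{bb})$ whenever $a\ne b$. Hence
$v(\det T)=v(\mu_g)$, which gives invertibility and the case $l=g$.

For $y=Qz$, the equation $F(y)=y$ reads $z=Mz^{(p)}$, where $M=SQ^\top Q^{(p)}$.
Since $\zeta^{p+1}=-1$, the columns of $M$ are $\zeta^pS_{*g}$, the $S_{*j}$, and
$\zeta S_{*1}+S_{*g}$. Grouping the indices as first, middle and last, the values of
the entries of $M$ are approximately
\begin{equation}\label{rough}
\begin{pmatrix}55&51&0\\69&65\text{ or }66&51\\72&69&55\end{pmatrix},
\end{equation}
with $65$ on the diagonal of the middle block and $66$ off it.

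Let $D=\mathrm{diag}(1,\theta,\dots,\theta,\theta^3)$ with $v(\theta)=1$, and put
$M'=D^{-1}MD^{(p)}$. Up to $O(\varepsilon)$ we have $v(M'_{ab})\ge r_a+c_b$, where
$$
r=(0,13,\dots,13,14),\qquad c=(55,51+p,\dots,51+p,3p).
$$
Note that $55<51+p<3p$. For $a,b<g$, equality holds except off the diagonal of the
middle block.

Let $1<l<g$, and consider all the terms of all the $l\times l$ minors of $M'$. By the
above, those whose value is minimal up to $O(\varepsilon)$ are
$$
M'_{11}\prod_{j\in J}M'_{jj}\quad(|J|=l-1),\qquad
M'_{a1}M'_{1b}\prod_{j\in J}M'_{jj}\quad(|J|=l-2),
$$
where $a,b\notin J$ are middle indices. The coefficients of $\varepsilon$ in their
values are $7\sum_Jj$ and $2a+b+7\sum_Jj$. There is a unique minimum, at $a=b=l$ and
$J=\{2,\dots,l-1\}$. So the leading principal minor $\Delta$ of $M'$ has strictly
smaller value than every other $l\times l$ minor, and
$$
v(\Delta)=v(\mu_l)+(p-1)(l-1).
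$$
This is also clear for $l=1$.

By Hensel's lemma, the equation $w=\Delta^{-1}(\bigwedge^lM')w^{(p)}$ has an integral
solution which reduces to $e_1\wedge\dots\wedge e_l$. The vector
$\eta_l=\Delta^{-1/(p-1)}\bigwedge^l(QD)\,w$ is fixed and has the stated value.

For $l=1$ the construction gives $v(z_j)>1$ and $v(z_g)>3$. Substituting these bounds
in $z=Mz^{(p)}$ and using \eqref{rough}, we obtain $v(z_j)\approx69-55$ and
$v(z_g)\approx72-55$.
\end{proof}

Let $\Gamma$ be the group of signed permutation matrices of size $g$. It is the
automorphism group of the principally polarized variety $E_0^g$. The next lemma
provides a substitute of small degree for the map $y\mapsto y^{(p)}$.

\begin{Lemma}\label{substitute}
There is a $\Gamma$-equivariant homogeneous polynomial map $\phi:k^g\to k^g$ of degree
$19$ such that
$$
v\bigl(T\phi(\eta_1)\bigr)=\frac{p-20}{p-1}\,v(S_{1g}).
$$
\end{Lemma}

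\begin{proof}
The points $[1:\zeta^2]$ and $[\zeta^2:1]$ are distinct. By Hermite interpolation
there is a binary form $\rho_0$ of degree $7$ such that
$\rho(X,Y)=XY^4\rho_0(X^2,Y^2)$ satisfies
$$
\rho(1,x)\equiv1,\qquad \rho(x,1)\equiv\zeta^p\pmod{(x-\zeta)^4}.
$$
Put $\phi(x)_a=\sum_{b\ne a}\rho(x_a,x_b)$ for $1\le a\le g$. This map is equivariant,
since $\rho$ is odd in $X$ and even in $Y$.

Write $[c]$ for an element of value at least $c-O(\varepsilon)$. By Lemma~\ref{fixed},
$$
\phi(\eta_1/a)=\bigl(1+[56],\,[14],\dots,[14],\,\zeta^p+[56]\bigr).
$$
Applying $Q^\top$ replaces the first coordinate by $[56]$. If we then apply $S$, the
term $\zeta^pS_{1g}$ in the first coordinate has value $\approx55$, and all other
terms in all coordinates are $[56]$. Hence $v(T\phi(\eta_1))=19v(a)+v(S_{1g})$, and
$v(a)=-v(S_{1g})/(p-1)$.
\end{proof}

Fix a basis $y=(y_1,\dots,y_g)$ of $\K^g$ consisting of $F$-fixed vectors, and consider
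the family over $\K[[t]]$ given by Lemma~\ref{comb}. Its generic fiber is smooth and
ordinary. By Hensel's lemma it has a Frobenius-fixed basis
$t^{-2/(p-1)}(y_i+O(t))$. This defines a point of the Igusa cover with values in
$\Omega=\K((t^{1/(p-1)}))$. On $\Omega$ consider the valuation
$$
\nu(ct^e+\text{higher terms})=(e,v(c))\in\Q\times\R,
$$
with the lexicographic order.

The entries of Frobenius in a frame on an \'etale chart are algebraic over the residue
field of this point. Suitable linear combinations of them have as leading coefficients
the $N$ entries in \eqref{table}, whose values are independent over $\Q$. Abhyankar's
inequality now shows that the point is the generic point of a component of the Igusa
cover, which we use to define $K$ and $R$. It also shows that
$\Lambda=\nu(K^*)$ is isomorphic to $\Z^N$, and that the second projection identifies
$\Lambda\otimes\Q$ with the $\Q$-span of these $N$ values.

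Thus the values of the entries in \eqref{table} are a basis of the $N$-dimensional space
$V=\Lambda\otimes\R$. The entries of $T$ and $y$ are algebraic over the field generated
by those in \eqref{table}. So the value of any nonzero polynomial expression in $T$ and
$y$ over $k$ is also an element of $V$.

\section{Non-Uniruledness of Moduli Spaces of Pointed Curves}\label{conclusion}

Let $\cP\subset V$ be the closed convex cone generated by $\nu(R\setminus0)$. By
Proposition~\ref{criterion}, our task is to show that $\cP=V$.

Fix a Siegel modular form $G$ of level one over $W$ which vanishes on the boundary of
$A_{g,W}^*$ and does not vanish at $E_0^g$. It exists by ampleness. We take its weight
$r$ so divisible that $\lambda^r$ and $L^r$ descend to the coarse space $Y$ of
$\mathcal{Y}$, which is a projective variety.

\begin{Lemma}\label{scalar}
Both $\nu(G)$ and $-\nu(G)$ lie in $\cP$.
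\end{Lemma}

\begin{proof}
The first assertion holds because $G\in R$. Let $Y_0\subset Y$ be the reduced fiber over
$E_0^g\in A_g^*$. Our family over $\K[[t]]$ lifts to an arc in $Y$, whose closed point $z$
lies in $Y_0$. By Lemma~\ref{comb}, each generator of $\cJ$ has order at least $2g$ in
$t$, while $H$ has order exactly $2g$. Hence, by Lemma~\ref{ideal},
$$
\tau=H^rG^{25-p}
$$
is a section of $L^r$ near $Y_0$ which does not vanish at $z$.

By Proposition~\ref{nef} and Fujita's vanishing theorem \cite{Fu}, which holds in every
characteristic, there is a very ample line bundle $A$ on $Y$ such that
$$
H^1(Y,\mathcal{I}_{Y_0}\otimes A\otimes L^{rm})=0\qquad\text{for all }m\ge0 .
$$
Choose $\sigma\in H^0(Y,A)$ which does not vanish at $z$. Then $\sigma\tau^m|_{Y_0}$
extends to a section $\sigma_m$ of $A\otimes L^{rm}$ on $Y$. Along the arc we have
$\sigma_m/(\sigma\tau^m)=1+O(t)$.

Since $\lambda$ is big, $A$ embeds in a power of $\lambda$. So $\sigma$ and $\sigma_m$
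give sections of powers of $\lambda$ on $\Mb_g$, and $\nu(\sigma_m)\in\cP$ by
Lemma~\ref{lift}. As $H=1$ on the Igusa cover,
$$
\nu(\sigma_m)=\nu(\sigma)-m\,(p-25)\,\nu(G).
$$
Divide by $m$ and let $m$ tend to infinity.
\end{proof}

The group $\Gamma$ acts on pairs $(T,y)$ by
$\gamma(T,y)=(\gamma T\gamma^{-1},\gamma y_1,\dots,\gamma y_g)$.

\begin{Lemma}\label{invariants}
Let $P$ be a polynomial over $k$, homogeneous in the entries of $T$ and homogeneous in the
entries of $y$. If $\min_{\gamma\in\Gamma}v\bigl(P(\gamma(T,y))\bigr)$ is finite, then it
lies in $\cP$.
\end{Lemma}

\begin{proof}
Suppose that the minimum is attained by exactly $e$ elements of $\Gamma$. The $e$-th
elementary symmetric function of the polynomials $P\circ\gamma$ then has $e$ times this
value. So we may assume that $P$ is invariant.

The diagonal entries of $T$ are distinct and the others are nonzero, so the stabilizer of
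$T$ in $\Gamma$ is $\{\pm1\}$. By interpolation on the orbit of $T$, there is a monomial $f$
such that $f_0=\sum_\gamma f(\gamma T\gamma^{-1})$ is nonzero.

Let $U$ be the locus $G\neq0$ in the moduli scheme over $W$ of principally polarized abelian
varieties with symplectic level $3$ structure. It is affine. The points above $E_0^g$ form
one orbit of $Sp_{2g}(\mathbb{F}_3)$, with stabilizer $\Gamma$. At one of them, let
$\mathfrak{m}$ be the maximal ideal in the special fiber, and let $\mathbf{T}$ be the matrix
of Frobenius in a frame lifting the standard basis. Its entries lie in $\mathfrak{m}$. By
\eqref{change}, $\Gamma$ acts on $\mathbf{T}$ by conjugation modulo $\mathfrak{m}^2$. Along
our arc $\mathbf{T}=t^2T+O(t^3)$.

Fix $m\ge1$, and let $n$ be the degree of $P^m$ in $y$. Since $U$ is affine, sections of
$\E^{\otimes n}$ on $U$ can be given arbitrary jets at finitely many points of the special
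fiber. Choose sections $\Phi_{\mathbf i}$ such that
$\sum\langle\Phi_{\mathbf i},y_{\mathbf i}\rangle$, as a polynomial in $y$, agrees with
$f(\mathbf{T})P(\mathbf{T},y)^m$ to high order at the chosen point. We also require them to
vanish to high order at the other points of the orbit. Sum these sections over
$Sp_{2g}(\mathbb{F}_3)$, pull them back by the Torelli map, and multiply them by a power $G^b$
so that they become regular on $\Mb_{g,W}$.

We obtain an element of $R$ whose quotient by $G^b$ has leading coefficient $f_0P(T,y)^m$
along the arc. By Lemma~\ref{scalar}, $v(f_0)+m\,v(P(T,y))\in\cP$. Again, divide by $m$ and
pass to the limit.
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{main}
Let $g\ge2$ and let $p\ge29$ be a prime. There is an integer $n_0\ge1$ such that, over
$\overline{\mathbb{F}}_p$,
$$
H^{3g-3+n_0}_{\text{\rm \'et}}(\Mc_{g,n_0},\Q_p)\neq0,
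$$
and $\Mc_{g,n}$ is not uniruled for any $n\ge n_0$.
\end{Theorem}

\begin{proof}
Put $\cP_0=\cP\cap(-\cP)$. This is a linear subspace of $V$. If a sum of elements of $\cP$
lies in $-\cP$, then each summand lies in $\cP_0$.

The vector $\eta_l$ is fixed by Frobenius, so it is an $\mathbb{F}_p$-linear combination of
wedge products of the $y_i$. Its coordinates are therefore polynomials in $y$ which $\Gamma$
permutes transitively up to sign. Lemmas~\ref{invariants} and~\ref{fixed} give
\begin{equation}\label{negative}
-v(\mu_l)\in\cP\qquad(1\le l\le g).
\end{equation}
The same argument applies to the coordinates of $T\phi(\eta_1)$, so $v(S_{1g})\in\cP$ by
Lemma~\ref{substitute}. Hence $v(S_{1g})$ and $v(\eta_1)$ lie in $\cP_0$.

The line spanned by $\eta_1$ reduces to the line $\ell=k(e_1+\zeta e_g)$. Since $\zeta^4\ne1$,
the stabilizer $\Gamma_0$ of $\ell$ is generated by $-1$ and the signed permutations of
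$e_2,\dots,e_{g-1}$. It commutes with $Q$. Choose a homogeneous polynomial $\chi$ over $k$ which
is nonzero on $\ell$ and vanishes on its other translates under $\Gamma$. Then
$$
v(\chi(\gamma\eta_1))\ge(\deg\chi)\,v(\eta_1),
$$
with equality exactly for $\gamma\in\Gamma_0$. Let $\mu$ be a monomial in the entries of $S$,
which are linear in those of $T$. Apply Lemma~\ref{invariants} to $\mu\cdot\chi(\eta_1)^m$ with
$m$ large. The minimum is attained on $\Gamma_0$, and $v(\eta_1)\in\cP_0$, so
$$
\min_{\gamma\in\Gamma_0}v\bigl(\mu(\gamma S\gamma^{-1})\bigr)\in\cP .
$$

Take for $\mu$ each of the monomials
$$
S_{11},\quad S_{gg},\quad m_g,\qquad\text{and}\qquad
m_l,\quad m_lS_{1l}^3,\quad m_lS_{lg}^3\quad(1<l<g).
$$
The first three are invariant under $\Gamma_0$. For the other three, the coefficient of
$\varepsilon$ in the value is $7\sum_{1<j<l}j+cl$, with $c=0,3,6$ respectively. As $c<7$, every
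permutation of the middle indices which changes the monomial increases this coefficient. Hence
the values of all these monomials lie in $\cP$.

The product of the first three is $\mu_g$, and the product of the last three is $\mu_l^3$. By
\eqref{negative}, all their values lie in $\cP_0$. Since $S_{ll}=m_{l+1}/m_l$, the subspace
$\cP_0$ contains the values of all the entries in \eqref{table}. These are a basis of $V$, so
$\cP=V$. Propositions~\ref{criterion} and~\ref{forms} complete the proof.
\end{proof}

Uniruledness is unaffected by extension of algebraically closed fields, and it passes to the
image of a generically finite dominant map. We therefore obtain the following consequence.

\begin{Corollary}
For $g$, $p$ and $n\ge n_0$ as above, no variety with a generically finite dominant map to
$\Mc_{g,n}$ is uniruled or unirational over any algebraically closed field of characteristic $p$.
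This applies to every component of the moduli spaces of $n$-pointed genus $g$ curves with a theta
characteristic or a level structure.
\end{Corollary}

Our argument leaves two problems open. The second was posed by Sawin \cite{Sa}.

\begin{Question}
{\rm Does the conclusion of Theorem~\ref{main} hold for every prime $p$ when $g$ is large, and how
small can $n_0$ be taken\,?}
\end{Question}

\begin{Question}
{\rm Is there a prime $p$ such that $\Mc_g$ is uniruled in characteristic $p$ for infinitely many
$g$\,?}
\end{Question}

\end{document}
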